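\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{problem}[equation]{Problem}
\newtheorem{example}[equation]{Example}
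\newtheorem{algo}[equation]{Algorithm}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}
\title[Hecke operators in quartic time]{Computing Hecke operators for arbitrary congruence subgroups in quartic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subseteq SL_2(\ZZ)$ be any fixed congruence subgroup. We give a deterministic algorithm which computes the Hecke operator $T_p$ on $S_2(\Gamma)$ in $\Ot(\log^4p)$ bit operations. The bound holds for every $p$, whatever the genus, and uses no unproved hypothesis. In higher weight we obtain the same bound after a precomputation, of expected polynomial cost, which depends only on the number of digits of $p$. Both results extend to all double coset operators of factored determinant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

A subgroup $G\subseteq GL_2(\ZZ/N\ZZ)$ determines a modular curve $X_G$ and a congruence subgroup $\Gamma_G$, made up of the matrices in $SL_2(\ZZ)$ that reduce into $G$. The arithmetic of $X_G$ modulo a prime $p$ is governed by Hecke eigenvalues at $p$, and one would like to compute them quickly.

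Assaf \cite{Assaf} does this with modular symbols. Suppose that $G$ is of real type, meaning normalized by $\diag(-1,1)$, and that $p\bmod N\in\det(G)$. His main theorem computes $T_p$ on $S_k(\Gamma_G)$ in $O(Cd\cdot k\log k\cdot p\log p)$ field operations, where $d$ is the dimension and $C$ is the cost of identifying a coset. This is exponential in the length of $p$.

For fixed $G$ and $k$, methods based on Galois representations run in time polynomial in $\log p$ \cite{Schoof85,Pila,EC,Bruin}, and so the question becomes one about the exponent. The natural target is $4$, the exponent that the Schoof--Elkies--Atkin (SEA) algorithm achieves heuristically for elliptic curves. We write $\Ot(x)$ for $x(\log x)^{O(1)}$.

\begin{problem}\label{prob}
For fixed $G$ and $k$, compute $T_p$ on $S_k(\Gamma_G)$ in $\Ot(\log^4p)$ bit operations, for every $p$.
\end{problem}

\subsection{Main Results}

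We solve Problem \ref{prob} in weight $2$. For $\alpha\in GL_2^+(\QQ)$, let $T_\alpha$ be the operator of the double coset $\Gamma_G\alpha\Gamma_G$, and let $D(\alpha)$ be the determinant of a primitive integral multiple of $\alpha$. Implied constants depend on $G$ and $k$ throughout.

\begin{thm}[Corollary \ref{cor:two}]\label{thm:A}
For every $G\subseteq GL_2(\ZZ/N\ZZ)$ there is a deterministic algorithm which, on input a prime $p$ with $p\bmod N\in\det(G)$, computes $T_p$ on $S_2(\Gamma_G)$ in
\[
\Ot(\log^4p)
\]
bit operations. More generally, on input any $\alpha\in GL_2^+(\QQ)$ of bit size at most $n$ and the factorization of $D(\alpha)$, it computes $T_\alpha$ in $\Ot(n^4)$ bit operations.
\end{thm}

The condition on $p$ is needed only for $T_p$ to be defined. The group need not be of real type, and $D(\alpha)$ need not be prime to $N$. In higher weight we reach the same exponent once some tables have been prepared.

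\begin{thm}[Corollary \ref{cor:higher}]\label{thm:B}
Fix $G$ and $k\ge2$. Given $n$, a Las Vegas algorithm builds in expected time $n^{O(1)}$ a table that does not depend on $p$ or $\alpha$. With random access to this table, a deterministic algorithm computes $T_p$ on $S_k(\Gamma_G)$ in $\Ot(n^4)$ bit operations, for any prime $p<2^n$ with $p\bmod N\in\det(G)$. The same bound holds for $T_\alpha$, with $\alpha$ given as in Theorem \ref{thm:A}.
\end{thm}

\begin{example}
The values of Ramanujan's $\tau$ at any $m$ primes below $2^n$ can be found in expected time $n^{O(1)}+m\cdot\Ot(n^4)$.
\end{example}

\begin{cor}[Corollary \ref{cor:zeta}]
If $G$ has surjective determinant, the zeta function of $X_G$ over $\FF_p$, for $p\nmid N$, can be computed deterministically in $\Ot(\log^4p)$ bit operations.
\end{cor}

\begin{rem}
We do not solve Problem \ref{prob} for $k>2$, because we cannot bound the precomputation by $\Ot(n^4)$. Proposition \ref{prop:advice} isolates what is missing: it would suffice to find certain short algebraic integers quickly, and we prove that they exist. We also do not track the dependence on $G$. In Theorem \ref{thm:A} it is at least exponential in the degrees of the Hecke fields, so modular symbols remain preferable for small $p$.
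\end{rem}

\subsection{Related Literature}

Table \ref{table} lists the best published exponents known to us in weight $2$. The middle rows take a variety over $\FF_p$ as input, whereas we reduce a fixed variety over $\QQ$. Shparlinski and Sutherland \cite{SS} proved the expected time $(\log p)^{4+o(1)}$ for the reductions of a fixed non-CM elliptic curve, under GRH and for almost all $p$.

\begin{table}[ht]
\small
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Source}&\textbf{Scope}&\textbf{Cost in $p$}&\textbf{Type}\\ \hline
\cite{Assaf}&$G$ of real type&$O(p\log p)$ field op.&deterministic\\ \hline
\cite{Pila}&dimension $g$&$(\log p)^{c(g)}$&deterministic\\
\cite{Abelard}&hyperelliptic, RM&$(\log p)^{9+o(1)}$&Las Vegas\\
\cite{GKS}&genus $2$, RM&$\Ot(\log^5p)$&\\
\cite{Schoof85}&genus $1$&$\Ot(\log^5p)$&deterministic\\
\cite{Schoof95}, \cite{Kieffer}&genus $1$; genus $2$, RM&$\Ot(\log^4p)$&heuristic\\ \hline
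Theorem \ref{thm:A}&every $G$&$\Ot(\log^4p)$&deterministic\\ \hline
\end{tabular}
\medskip
\caption{Complexities in weight $2$ (RM: real multiplication)}\label{table}
\end{table}

In higher weight, polynomial time is due to Couveignes, Edixhoven et al.\ \cite{EC} in level one and to Bruin \cite{BruinThesis,Bruin} in higher level. Javanpeykar \cite{Jav} made Bruin's algorithm polynomial in every level under GRH, and Zeng and Yin \cite{ZY} analysed the exponent for $\tau(p)$. Our precomputation in Theorem \ref{thm:B} starts from Bruin's algorithm.

Like all these works, we follow Schoof in finding an eigenvalue $a_p$ modulo many small primes $\ell$, as the trace of Frobenius on a plane $V$ over $\FF_\ell$. Working with all $\ell^2$ points of $V$ leads to the exponent $5$. SEA saves a factor $\ell$ when Frobenius fixes a line of $V$, and is heuristic because one cannot prove that this happens often enough. We save the factor $\ell$ whether or not a line is fixed. We compute Frobenius on a set of about $\ell$ points, lift its graph to characteristic zero, and extract a cross ratio by fast convolutions over $\CC$. This requires coordinates of very small height, which in weight $2$ we build from theta functions.

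Several ingredients are borrowed. Dividing $V$ by the scalars of odd order is Mascot's idea \cite{Mascot}. Identifying Frobenius from $X^p$ and labelled complex roots is due to T.~and V.~Dokchitser \cite{DD}; their resolvents would have total degree about $\ell^3$ here, which is too large for us. Van der Hoeven and Lecerf \cite{vdHL} used complex roots to speed up modular composition. Products of theta functions indexed by a sum of squares occur in the isogeny formulas of Cosset and Robert \cite{CR}. The tables in Section \ref{sec:higher} are those of Kedlaya and Umans \cite{KU}.

\subsection{Organization}

Section \ref{sec:setup} fixes notation. Section \ref{sec:hecke} reduces both theorems to finding $a_p$ modulo one small prime in cubic time. Section \ref{sec:trace} is the central step: it solves this problem given suitable coordinates, which we call a frame. Section \ref{sec:two} constructs frames in weight $2$, Section \ref{sec:higher} treats higher weight, and Section \ref{sec:app} gives the application to zeta functions.

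\section{Setup and Notation}\label{sec:setup}

\subsection{Modular Forms}

Fix $G$ and $k\ge2$, and put $\Gamma=\Gamma_G$. For $\gamma=\smat abcd\in GL_2^+(\QQ)$ let $f|_\gamma(z)=(\det\gamma)^{k-1}(cz+d)^{-k}f(\gamma z)$. Then $T_\alpha f=\sum_{\gamma\in\Gamma\backslash\Gamma\alpha\Gamma}f|_\gamma$, a sum of $I_{\alpha,\Gamma}=[\Gamma:\Gamma\cap\alpha^{-1}\Gamma\alpha]$ terms. As in \cite{Assaf}, $T_p=T_\alpha$ for an integral $\alpha$ of determinant $p$ that reduces into $G$. One can take $\alpha=\diag(1,p)\gamma$ with $\gamma$ in a fixed finite subset of $SL_2(\ZZ)$.

To compute $T_\alpha$ means to output its exact matrix in a fixed basis of $S_k(\Gamma)$ with algebraic Fourier coefficients. The entries lie in a fixed number field.

We embed $\overline\QQ$ in $\CC$ and write $G_L$ for the absolute Galois group of a number field $L$. Let $f=\sum a_mq^m$ be a newform of weight $k$, level $M$, character $\varepsilon$ and coefficient field $K$. Let $\lambda$ be a prime of $K$ with residue field $\FF_\ell$. By Eichler, Shimura and Deligne, there is a two-dimensional representation $V$ of $G_\QQ$ over $\FF_\ell$, unramified outside $M\ell$, on which a Frobenius element $F$ at $p\nmid M\ell$ satisfies
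\begin{equation}\label{eq:ES}
\tr F=a_p\bmod\lambda,\qquad\det F=\varepsilon(p)p^{k-1}\bmod\lambda.
\end{equation}
Moreover, all conjugates of $a_p$ have absolute value at most $2p^{(k-1)/2}$.

\subsection{Arithmetic}

We count bit operations on a random access machine with logarithmic cost. Finitely many objects depending only on $G$ and $k$, including the eigenvalues at bounded primes, are considered part of the algorithm. We may therefore assume that $n$ is large.

We use the usual softly linear algorithms for integers and for polynomials over finite fields: multiplication, division, extended gcd, squarefree decomposition, multipoint evaluation, interpolation and Chinese remaindering \cite{vzGG}. A complex number is known \emph{to $B$ bits} if it is known with absolute error at most $2^{-B}$.

\begin{lem}\label{lem:num}
Each of the following can be computed to $B$ bits in $\Ot(\nu B)$ bit operations, from inputs known to $\Ot(B)$ bits.
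\begin{enumerate}
\item The convolution of two functions bounded by $2^B$ on a group of order $\nu\le2^B$ that is a product of at most two cyclic groups.
\item The coefficients of $\prod_{i=1}^\nu(X-z_i)$, where $|z_i|\le2^h$, $h\ge1$ and $\nu h\le B$.
\item The values at these $z_i$ of a polynomial of degree less than $\nu$ with coefficients bounded by $2^B$.
\end{enumerate}
\end{lem}

Part (1) is Kronecker substitution. For (2) and (3), see \cite{KS}; no separation between the $z_i$ is required.

\section{Hecke Operators}\label{sec:hecke}

\subsection{Reduction to Eigenvalues}

\begin{prop}\label{prop:reduce}
Let $\alpha$ have bit size at most $n$, and let $m=D(\alpha)$ be given in factored form. Suppose that $a_p(f)$ is known for all primes $p\mid m$ with $p\nmid N$ and all newforms $f$ of weight $k$ and level dividing $N^2$. Then $T_\alpha$ can be computed in $\Ot(n^3)$ bit operations.
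\end{prop}

\begin{proof}
A positive scalar $t$ acts by $t^{k-2}$. After computing a Smith normal form we may thus assume that $\alpha=\gamma_1\delta\gamma_2$, with $\gamma_i\in SL_2(\ZZ)$ and $\delta=\diag(1,m)$.

For a cusp form $h$ of any level, let $\pr_\Gamma h$ be the average of its finite $\Gamma$-orbit. Then $T_\alpha f=I_{\alpha,\Gamma}\pr_\Gamma(f|_\alpha)$. Put $\Gamma'=\diag(N,1)\Gamma_1(N^2)\diag(N,1)^{-1}\subseteq\Gamma(N)$, and let $T'$ be the operator of $\Gamma'\delta\Gamma'$. We have $f|_{\gamma_1}\in S_k(\Gamma')$ and $\gamma_2^{-1}\Gamma'\gamma_2\subseteq\Gamma$, so we may average over $\Gamma'$ first:
\[
T_\alpha f=\frac{I_{\alpha,\Gamma}}{I_{\delta,\Gamma'}}\,\pr_\Gamma\Big(\big(T'(f|_{\gamma_1})\big)\big|_{\gamma_2}\Big),
\qquad I_{\delta,\Gamma'}=m\prod_{p\mid m,\ p\nmid N}(1+p^{-1}).
\]
The maps applied before and after $T'$ depend only on $\gamma_1,\gamma_2$ modulo $N$. They preserve algebraicity of Fourier coefficients, so their matrices belong to a fixed finite list.

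Identify $S_k(\Gamma')$ with $S_k(\Gamma_1(N^2))$ by $h\mapsto h(Nz)$. In terms of the standard operators on that space we have \cite[\S\S3.3--3.5]{Shimura}
\[
T'=\prod_{p^e\parallel m}\big(T_{p^e}-p^{k-2}\langle p\rangle T_{p^{e-2}}\big),\qquad
T_{p^{e+1}}=T_pT_{p^e}-p^{k-1}\langle p\rangle T_{p^{e-1}},
\]
where $T_{p^{-1}}=0$, and $\langle p\rangle=0$ for $p\mid N$. The forms $f(tz)$, with $f$ a newform, give a basis in which $T_p$ is diagonal with entries $a_p(f)$ for every $p\nmid N$. The remaining $T_p$ and the $\langle p\rangle$ are finitely many fixed matrices. So $T'$ costs $O(n)$ operations on numbers of $O(n)$ bits.

It remains to find $I_{\alpha,\Gamma}$. The group $\gamma_2(\Gamma\cap\alpha^{-1}\Gamma\alpha)\gamma_2^{-1}$ consists of those $\smat a{mb}cd\in\Gamma^0(m)$ for which, modulo $N$,
\begin{equation}\label{eq:cond}
\smat a{mb}cd\in\gamma_2G\gamma_2^{-1}\quad\text{and}\quad\smat ab{mc}d\in\gamma_1^{-1}G\gamma_1.
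\end{equation}
The equation $ad-mbc=1$ defines a smooth group scheme over $\ZZ$. By Hensel's lemma and strong approximation, $\Gamma^0(m)$ surjects onto its group of solutions in $(\ZZ/N\ZZ)^4$. We find by enumeration the proportion $\mu$ of these solutions that satisfy \eqref{eq:cond}. Then $I_{\alpha,\Gamma}=m\prod_{p\mid m}(1+p^{-1})/(\mu[SL_2(\ZZ):\Gamma])$.
\end{proof}

\subsection{Reduction to Small Primes}

From now on $f$ is a fixed newform, with $M$, $\varepsilon$ and $K$ as above, $g=[K:\QQ]$, and $p$ is a prime with $2^{n-1}\le p<2^n$. Let $C_f$ be a large constant.

\begin{defn}
A prime $\lambda$ of $K$ is \emph{admissible} if its norm is a prime $\ell$ with $n<\ell\le C_fn$, and the largest power $r$ of $2$ dividing $\ell-1$ is at most $\log^2n$.
\end{defn}

There are $O(n)$ admissible primes. They depend only on $n$, and can be listed by trying all residues modulo $\ell$ as roots of a fixed polynomial defining $K$.

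\begin{prop}\label{prop:crt}
The eigenvalue $a_p$ can be recovered in $\Ot(n^3)$ bit operations from its residues modulo the admissible primes.
\end{prop}

\begin{proof}
By the prime ideal theorem, $\sum\log\ell=(C_f-1+o(1))n$, where the sum runs over the degree one primes of norm $\ell\in(n,C_fn]$. Only $O(n/\log^2n)$ integers $\ell$ in this range fail the condition on $r$, and they contribute $o(n)$. So the product $I$ of the admissible primes has norm at least $e^{(C_f-2)n}$, and each nonzero element of $I$ has a conjugate of absolute value at least $e^{(C_f-2)n/g}$.

By Chinese remaindering we know the class $a_p+I$. Lattice reduction and rounding in the fixed dimension $g$ find an element of this class that is shortest up to a constant factor. Its difference from $a_p$ lies in $I$ and has all conjugates $O(2^{kn/2})$. This difference is zero if $C_f$ is large enough.
\end{proof}

Our task is now to compute $a_p\bmod\lambda$ in $\Ot(n^3)$ bit operations.

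\section{Traces of Frobenius}\label{sec:trace}

\subsection{A Small Galois Set}

Let $\lambda$ be admissible, and let $V$ be a representation satisfying \eqref{eq:ES}, with a chosen basis and determinant form $[\cdot,\cdot]$. Write $\FF_\ell^\times=R\times S$, where $|R|=r$ and $|S|$ is odd. Put
\[
\Omega=(V\smallsetminus\{0\})/S,\qquad\nu=|\Omega|=r(\ell+1)=O(n\log^2n).
\]
We use the same letter for a vector and its class in $\Omega$. Fix a prime $\fP$ of $\overline\ZZ$ above $p$. Let $F\in GL(V)$ be the corresponding Frobenius, and put $a=\tr F$ and $b=\det F$. We know $b$ and want $a$.

For $P\ne0$ choose a basis $P,P'$ of $V$, and set $t_P(xP+yP')=x/y$. This function is defined at the points of $\Omega$ off the line $\FF_\ell P$. Rescaling $P$ or changing $P'$ composes $t_P$ with an affine bijection of $\FF_\ell$.

\begin{lem}\label{lem:linear}
\begin{enumerate}
\item An element of $\FF_\ell^\times$ is determined by its square and its class modulo $S$.
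\item If $F$ is not scalar, at most $2r$ points of $\Omega$ are eigenvectors of $F$.
\item If $P$ is not an eigenvector, then $[P,F^2P]=a[P,FP]$. If also $a\ne0$, then $F^{-1}P$, $FP$ and $F^2P$ lie off $\FF_\ell P$, and
\begin{equation}\label{eq:ratio}
\frac{t_P(FP)-t_P(F^{-1}P)}{t_P(FP)-t_P(F^2P)}=\frac{a^2}{b}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $-1\notin S$, and (2) because there are at most two eigenlines. The first identity in (3) follows from $F^2=aF-b$. For the rest take $P'=FP-aP$. Then $F$ has matrix $\smat a{-b}10$, and $t_P$ takes the values $0$, $a$ and $a-b/a$ at $F^{-1}P$, $FP$ and $F^2P$.
\end{proof}

Let $\cO$ be the ring of $G_\QQ$-equivariant functions $\Omega\to\overline\ZZ$. For $x\in\cO$ we have
\[
\Phi_x(X):=\prod_{P\in\Omega}(X-x(P))\in\ZZ[X],\qquad x(FP)\equiv x(P)^p\pmod\fP.
\]
Let $\Omega_x$ be the set of $P$ for which $x(P)$ is a simple root of $\Phi_x$ modulo $\fP$. The congruence shows that $F\Omega_x=\Omega_x$.

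\begin{defn}
We call $x\in\cO$ \emph{small} if $\max_P|x(P)|\le\exp(O(\log^2n))$, and \emph{good at $p$} if $|\Omega_x|>2r$.
\end{defn}

Elements of $\cO$ will be given by approximations of their complex values, indexed by $\Omega$. The algorithms of this section need to know neither $\fP$ nor the Galois action.

\subsection{Efficient Computation of the Trace}

\begin{algo}\label{algo:trace}
$\operatorname{Trace}(x,p,b)$. The trace of Frobenius on $V$.

\textbf{Input:} the prime $p$, the determinant $b$, and a small $x\in\cO$ that is good at $p$.

\textbf{Output:} $a=\tr F$.
\begin{enumerate}
\item Compute $\Phi=\Phi_x$ by rounding. Find the product $\Phi_1$ of the simple irreducible factors of $\Phi\bmod p$ by squarefree decomposition, and $\iota\in\FF_p[X]$ with $\iota\Phi'\equiv1\bmod\Phi_1$.
\item Put $\Delta(X,Y)=(\Phi(X)-\Phi(Y))/(X-Y)$. For $j=1,2$ compute $\xi_j=X^{p^j}\bmod(p,\Phi)$ and
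\[
\iota(Y)\,\Delta(\xi_j,Y)\bmod(p,\Phi(X),\Phi(Y)).
\]
Lift the result to $\Pi_j\in\ZZ[X,Y]$, with degrees less than $\nu$ and coefficients in $[0,p)$.
\item For all $P,Q\in\Omega$ approximate the complex numbers $\phi_j(P,Q)=\Pi_j(x(P),x(Q))$. Put $\phi_{-1}(P,Q)=\phi_1(Q,P)$.
\item For each $P$ fix a representative and a coordinate $t_P$. For $j\in\{-1,1,2\}$, $c\in R$ and $t,d\in\FF_\ell$, form
\begin{gather*}
u_j(P,c)=\sum_{[P,Q]\in cS}\phi_j(P,Q),\qquad v_j(P,t)=\sum_{t_P(Q)=t}\phi_j(P,Q),\\
w_j(P,d)=\sum_{t\in\FF_\ell}v_1(P,t)\,v_j(P,t-d).
\end{gather*}
\item Round the following sums to integers, and replace them by their residues in $[0,p)$:
\begin{align*}
Z_1(c)&=\sum_P\phi_1(P,cP)&&(c\in R),\\
Z_2(c)&=\sum_P\sum_{c'\in R}u_1(P,c')\,u_2(P,cc')&&(c\in R),\\
Z_3(c)&=\sum_P\sum_{d\ne0}w_{-1}(P,cd)\,w_2(P,d)&&(c\in\FF_\ell^\times).
\end{align*}
\item If some $Z_1(c)>2r$, return $2\mu$, where $\mu\in cS$ and $\mu^2=b$. Otherwise, if $Z_2=0$, return $0$. Otherwise take $c,c'$ with $Z_2(c)\ne0$ and $Z_3(c')\ne0$, and return the element of $cS$ with square $bc'$.
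\end{enumerate}
\end{algo}

\begin{thm}\label{thm:trace}
Algorithm \ref{algo:trace} is correct. It needs $x$ to $\Ot(n)$ bits and takes $\Ot(n^3)$ bit operations.
\end{thm}

\begin{proof}
We first check that the sums in step (5) are rational integers. The $\phi_j(P,Q)$ are algebraic integers, and $\sigma\phi_j(P,Q)=\phi_j(\sigma P,\sigma Q)$ for $\sigma\in G_\QQ$. The term of each sum indexed by $P$ does not depend on the choices in step (4), since other choices only rescale $c'$ or $d$. As $\sigma$ acts linearly on $V$, it multiplies $[\cdot,\cdot]$ by a constant and carries $t_P$ to a possible choice of $t_{\sigma P}$. So $\sigma$ sends the term indexed by $P$ to the term indexed by $\sigma P$, and fixes the sums.

Next we reduce modulo $\fP$. For $Q,Q'\in\Omega$,
\[
\Delta(x(Q'),x(Q))=\prod_{Q''\ne Q'}\big(x(Q)-x(Q'')\big),
\]
which is $0$ if $Q\ne Q'$ and $\Phi'(x(Q))$ if $Q=Q'$. Modulo $\fP$, the product $\iota(x(Q))\Phi'(x(Q))$ is $1$ if $Q\in\Omega_x$ and $0$ otherwise. Since $\xi_j(x(P))\equiv x(F^jP)$, we obtain for $j\in\{-1,1,2\}$
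\begin{equation}\label{eq:graph}
\phi_j(P,Q)\equiv\begin{cases}1&\text{if }P\in\Omega_x\text{ and }Q=F^jP,\\0&\text{otherwise}\end{cases}\pmod\fP.
\end{equation}
Let $e$ be the number of points of $\Omega_x$ that are not eigenvectors. By \eqref{eq:graph}, Lemma \ref{lem:linear}(3) and the inequality $\nu<p$, the residues in step (5) are as follows:
\begin{itemize}
\item $Z_1(c)$ is the number of $P\in\Omega_x$ with $FP=cP$ in $\Omega$;
\item $Z_2(c)$ is $e$ if $a\in cS$, and $0$ otherwise;
\item $Z_3(c)$ is $e$ if $a^2=bc$, and $0$ otherwise.
\end{itemize}
If $F$ is a scalar $\mu\in cS$, then $Z_1(c)=|\Omega_x|>2r$. If $F$ is not scalar, Lemma \ref{lem:linear}(2) gives $Z_1\le2r$ and $e>0$. Step (6) is therefore correct, by Lemma \ref{lem:linear}(1).

We turn to the cost. Since $x$ is small and $\nu=\Ot(n)$, all complex numbers that occur are bounded by $2^{\Ot(n)}$. The final sums have degree at most $4$ in the $\phi_j$, so a working precision of $\Ot(n)$ bits makes all roundings correct. Step (1) costs $\Ot(n^2)$. In step (2), each $\xi_j$ takes $O(n)$ multiplications modulo $(p,\Phi)$. The coefficients of $\Delta(\xi_j,Y)$ take $\nu$ more by Horner's rule, and multiplying by $\iota(Y)$ takes another $\nu$. Each multiplication costs $\Ot(n^2)$. Step (3) consists of $O(\nu)$ applications of Lemma \ref{lem:num}(3), first in $X$ and then in $Y$.

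For each $P$, steps (4) and (5) require $O(\nu+r^2)$ arithmetic operations, a bounded number of convolutions on $\FF_\ell$, and one convolution on the cyclic group $\FF_\ell^\times$, whose logarithms we tabulate. The last convolution handles all $c$ at once. By Lemma \ref{lem:num}(1), this is $\Ot(n^2)$ for each of the $\nu$ points.
\end{proof}

\subsection{Frames}

A small element need not be good at $p$, even if its complex values are distinct. We therefore start from several elements and combine them in a way that depends on $p$.

\begin{defn}
A \emph{frame} is a list of small elements $y_0,\dots,y_{s-1}\in\cO$, with $s=O(\log n)$, whose monomials of degree at most $s$ span $\CC^\Omega$.
\end{defn}

\begin{lem}\label{lem:good}
Given a frame, $\sum_ic^iy_i$ is good at $p$ for some integer $1\le c\le2\nu s$.
\end{lem}

\begin{proof}
Choose $\nu$ independent monomials of degree at most $s$, and let $D$ be the determinant of their values, with columns indexed by $\Omega$. Galois permutes the columns, so $D^2$ is a nonzero integer. Also $\log|D|=O(\nu\log^3n)$.

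Call $P$ and $Q$ equivalent if $y_i(P)\equiv y_i(Q)\bmod\fP$ for all $i$, and suppose there are $\nu-e$ classes. Subtracting equivalent columns makes $e$ columns vanish modulo $\fP$. The entries lie in the field cut out by $V$, which is unramified at $p$. Hence $p^{2e}\mid D^2$, and $e=O(\log^5n)$.

At least $\nu-2e$ points $P$ are alone in their class. For such a $P$ and any $Q\ne P$, the polynomial $\sum_ic^i(y_i(P)-y_i(Q))$ in $c$ is nonzero modulo $\fP$, so it has fewer than $s$ roots. As $2\nu s<p$, the point $P$ gives a simple root for at least half of the allowed values of $c$. Some $c$ therefore gives at least $(\nu-2e)/2>2r$ simple roots.
\end{proof}

\begin{cor}\label{cor:frame}
From a frame known to a suitable precision of $\Ot(n)$ bits, $a_p\bmod\lambda$ can be computed deterministically in $\Ot(n^3)$ bit operations.
\end{cor}

\begin{proof}
The $\Ot(n)$ candidates of Lemma \ref{lem:good} are small. Step (1) of Algorithm \ref{algo:trace} tests each of them in time $\Ot(n^2)$, because $|\Omega_x|=\deg\Phi_1$. Apply Theorem \ref{thm:trace} to a good one.
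\end{proof}

We shall recognize frames by the next criterion. Number the points of $\Omega$ from $0$ to $\nu-1$, and let $\beta_j:\Omega\to\{0,1\}$, for $1\le j\le m=\lceil\log_2\nu\rceil$, be the binary digits of this numbering.

\begin{lem}\label{lem:criterion}
A list of $2m$ small elements of $\cO$ is a frame if its complex span contains functions $w_1,\dots,w_m$ with $|w_j-\beta_j|\le\nu^{-3}$ on $\Omega$.
\end{lem}

\begin{proof}
For $P\in\Omega$ put $e_P=\prod_{\beta_j(P)=1}w_j\prod_{\beta_j(P)=0}(1-w_j)$. Each entry of the matrix $(e_P(Q))$ differs from that of the identity by at most $(1+\nu^{-3})^m-1<1/\nu$. So this matrix is invertible.
\end{proof}

\section{Explicit Computation of Frames in Weight 2}\label{sec:two}

Let $k=2$, and let $A/\QQ$ be the abelian variety of dimension $g$ attached to $f$, chosen in its isogeny class so that the ring of integers of $K$ acts on it. Write $A(\CC)=\CC^g/\Lambda$. Then $V=A[\lambda]=\lambda^{-1}\Lambda/\Lambda$ satisfies \eqref{eq:ES}; see \cite[\S9.5]{DS}.

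A basis of $\Lambda$ identifies $A(\CC)$ with $\RR^{2g}/\ZZ^{2g}$, where we measure distances in the supremum norm. The integers of $K$ and complex conjugation $\tau$ act through fixed integer matrices. Linear algebra modulo $\ell$ therefore gives vectors $z_1,z_2\in\ell^{-1}\ZZ^{2g}\cap[0,1)^{2g}$ representing a basis $P_1,P_2$ of $V$, and the action of $\tau$ on $V$.

\subsection{Theta Functions}

We refer to \cite{BL} for the analytic theory. Let $\cL$ be a large even power $\cL_0^{\otimes c}$ of a symmetric ample line bundle over $\QQ$, rigidified by a rational trivialization at the origin. Its Appell--Humbert datum is $(H,1)$, where $H=cH_0$ is positive definite and $E=\operatorname{Im}H$ takes even values on $\Lambda\times\Lambda$. A section $s$ corresponds to an entire function $\theta_s$ with
\[
\theta_s(z+\omega)=e^{\pi H(z,\omega)+\pi H(\omega,\omega)/2}\,\theta_s(z)\qquad(\omega\in\Lambda).
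\]
We normalize this correspondence so that $\theta_s(0)$ is the value of $s$ in the rigidification. The function $\vartheta_s(z)=e^{-\pi H(z,z)/2}\theta_s(z)$ satisfies
\begin{equation}\label{eq:period}
\vartheta_s(z+\omega)=e^{\pi iE(z,\omega)}\vartheta_s(z),
\end{equation}
so that $|\vartheta_s|$ is a continuous function on $A(\CC)$. The next lemma is the familiar construction of peak sections.

\begin{lem}\label{lem:peak}
For large $c$ there is a finite set $\Sigma$ of sections of $\cL$, defined over $\QQ(i)$, with the following properties.
\begin{enumerate}
\item For $s\in\Sigma$ we have $|\vartheta_s|<1.01$, and the subset of $A(\CC)$ where $|\vartheta_s|\ge0.01$ has diameter at most $1/10$.
\item At every point of $A(\CC)$, some $s\in\Sigma$ has $|\vartheta_s|>0.99$.
\end{enumerate}
\end{lem}

\begin{proof}
For $w\in\CC^g$ let $h_w(z)=\exp\big(-\frac\pi2H(z-w,z-w)+\pi iE(z,w)\big)$. The series
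\[
\sum_{\omega\in\Lambda}e^{-\pi iE(z,\omega)}h_w(z+\omega)
\]
satisfies \eqref{eq:period}, and its product with $e^{\pi H(z,z)/2}$ is entire. So it equals $\vartheta_s$ for a complex section $s$. As $c\to\infty$, the terms for which $z+\omega-w$ has norm at least $1/20$ have total absolute value tending to $0$, uniformly in $z$ and $w$. There is at most one other term. Its absolute value is at most $1$, with equality if $z=w$.

Thus for large $c$ we have $|\vartheta_s|<1.01$ everywhere, $|\vartheta_s|<0.01$ at distance at least $1/20$ from $w$, and $|\vartheta_s(w)|>0.99$. These inequalities persist for a nearby section defined over $\QQ(i)$. The last one holds on a neighborhood of $w$, and finitely many such neighborhoods cover $A(\CC)$.
\end{proof}

Fix such a $c\ge4$ and $\Sigma$; they do not depend on $\ell$. Then $\cL$ is very ample and $\operatorname{Sym}^2H^0(\cL)\to H^0(\cL^2)$ is surjective \cite[\S\S4.5, 7.3]{BL}. Let $\vartheta$ be the column vector of the functions $\vartheta_s$ as $s$ runs through a $\QQ$-basis of $H^0(A,\cL)$, chosen so that $\vartheta(0)=(1,0,\dots,0)^t$. The norm $\|\vartheta\|$ is periodic and nowhere zero, so it lies between two positive constants.

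\begin{lem}\label{lem:theta}
Let $B=\Ot(n)$ and let $0\le e\le\ell$ be an integer. The vectors $\vartheta(e(jz_1+j'z_2))$, for $0\le j,j'<\ell$, can all be computed to $B$ bits in $\Ot(n^3)$ bit operations.
\end{lem}

\begin{proof}
The pullback of $\cL\boxtimes\cL$ by $(z,w)\mapsto(z+w,z-w)$ is isomorphic to $\cL^2\boxtimes\cL^2$ as a rigidified bundle over $\QQ$. Together with the parallelogram law for $H$, this gives
\[
\vartheta(z+w)\,\vartheta(z-w)^t=\mathcal M(\vartheta(z),\vartheta(w))
\]
for a fixed matrix $\mathcal M$ of biquadratic forms over $\QQ$. Hence
\begin{equation}\label{eq:add}
\vartheta(z+w)=\mathcal M(\vartheta(z),\vartheta(w))\,\overline{\vartheta(z-w)}\big/\|\vartheta(z-w)\|^2.
\end{equation}
By the bounds on $\|\vartheta\|$, each use of \eqref{eq:add} loses $O(1)$ bits. Put $J=B+C'\ell$ for a large constant $C'$. We work with $O(J)$ bits, in three stages.

First we find $\vartheta(2^{-J}\omega)$ for $\omega\in\{0,1\}^{2g}$. Taking $z=w$ gives a polynomial self-map $\mathcal D$, defined over $\QQ$, of the punctured affine cone over $A$, with $\mathcal D(t\vartheta(z))=t^4\vartheta(2z)$. It is \'etale with finite fibers, and fixes $\vartheta(0)$. Its local inverse at $\vartheta(0)$ is a fixed algebraic map, which sends $\vartheta(z)$ to $\vartheta(z/2)$ for $z$ near $0$. Newton's method evaluates this map in $\Ot(J)$ operations with a loss of $O(1)$ bits. We iterate it starting from $\vartheta(2^{-J_0}\omega)$, for a large constant $J_0$. These starting vectors are fixed and algebraic, since $\mathcal D^{J_0}$ sends them to $\vartheta(\omega)=\vartheta(0)$.

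Second, we find $\vartheta(z)$ for $z\in\{z_1,z_2,z_1+z_2\}$. For $\mathbf j\in\ZZ^{2g}$ let $\mathcal C(\mathbf j)=2^{-J}(\mathbf j+\{0,1\}^{2g})$. If $\mathbf b\in\{0,1\}^{2g}$, every point of $\mathcal C(2\mathbf j+\mathbf b)$ is the sum of two points of $\mathcal C(\mathbf j)$ whose difference lies in $\mathcal C(0)$. So $J+1$ rounds of \eqref{eq:add} lead from $\mathcal C(0)$ to $\mathcal C(\lfloor2^Jz\rfloor)$. As $\vartheta$ is Lipschitz on bounded sets, this yields $\vartheta(z)$ to $J-O(1)$ bits. The first two stages cost $\Ot(J^2)$.

Third, we apply \eqref{eq:add} with $w=z_1$ to fill in $\vartheta(jz_1+j'z_2)$ for $j'=0,1$, and then with $w=z_2$ for the other $j'$. This takes $O(\ell^2)$ steps, of depth at most $2\ell$, and so loses $O(\ell)$ bits. The values at the multiples by $e$ follow from \eqref{eq:period}, in which the factors are explicit $\ell$-th roots of unity.
\end{proof}

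\subsection{Functions of Bounded Height on $V$}

Write $\ell^2=e_0^2+e_1^2+\dots+e_4^2$ with integers $e_j\ge0$ and $e_0=1$. This is possible by Lagrange's theorem, and sorting the sums of two squares finds a solution in time $\Ot(\ell^2)$. For $\mathbf s=(s_0,\dots,s_4)\in\Sigma^5$ and $z\in\lambda^{-1}\Lambda$, put
\[
u_{\mathbf s}(z)=\prod_{j=0}^4\vartheta_{s_j}(e_jz).
\]

\begin{prop}\label{prop:integral}
Each $u_{\mathbf s}$ defines a $G_{\QQ(i)}$-equivariant function $V\to\overline\QQ$. There is a positive integer $D_0$, independent of $\lambda$, such that all values of $D_0u_{\mathbf s}$ are algebraic integers.
\end{prop}

\begin{proof}
Since $\cL$ is symmetric, there is a unique isomorphism of rigidified bundles
\[
\psi:\bigotimes_j[e_j]^*\cL\longrightarrow[\ell]^*\cL,
\]
and it is defined over $\QQ$. Both sides have datum $(\ell^2H,1)$, and by uniqueness $\psi$ is the identity on theta functions. Let $s_*$ be our first basis section, so that $\theta_{s_*}(0)=1$. The quotient $\psi(\bigotimes_j[e_j]^*s_j)/[\ell]^*s_*$ is a rational function on $A$, defined over $\QQ(i)$ and regular on $A[\ell]$. The exponential factors cancel, so its value at $z$ is $\prod_j\vartheta_{s_j}(e_jz)/\vartheta_{s_*}(\ell z)$. For $\ell z\in\Lambda$ the denominator is $1$, by \eqref{eq:period}. This proves the first claim.

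At each finite place $v$, rigidified line bundles on $A$ carry canonical metrics. These are compatible with tensor products, isomorphisms and pullback by homomorphisms, and the rigidification has norm $1$. The norm of a fixed global section is bounded at each $v$, and bounded by $1$ at almost all $v$ \cite[\S9.5]{BG}. So there is a positive integer $D_1$ with $\|D_1s\|_v\le1$ everywhere, for all $s\in\Sigma$ and all finite $v$. Then
\[
|D_1^5u_{\mathbf s}(P)|_v=\prod_j\|D_1s_j(e_jP)\|_v\big/\|s_*(0)\|_v\le1,
\]
and we take $D_0=D_1^5$.
\end{proof}

\subsection{Construction of a Frame}

Call a function on $V$ or $\Omega$ \emph{accessible} if it has the following three properties. It is $G_{\QQ(i)}$-equivariant. It becomes integral after multiplication by a known positive integer of size $\exp(O(\log^2n))$. For any $B=\Ot(n)$, all its values can be computed to $B$ bits in $\Ot(n^3)$ bit operations. The $u_{\mathbf s}$ are accessible by Lemma \ref{lem:theta} and Proposition \ref{prop:integral}.

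\begin{lem}\label{lem:delta}
For any $P_0\in V$ we can construct an accessible function that differs from the indicator function of $P_0$ by at most $\ell^{-10}$ at every point of $V$.
\end{lem}

\begin{proof}
For each $t\in\FF_\ell^\times$, use Lemma \ref{lem:peak}(2) and the computed values to choose $\mathbf s(t)\in\Sigma^5$ with $|\vartheta_{s_j(t)}|>0.98$ at $e_jtP_0$ for every $j$. Then $|u_{\mathbf s(t)}(tP_0)|>0.9$. Choose $c_t\in\ell^{-12}\ZZ[i]$ with $|c_tu_{\mathbf s(t)}(tP_0)-1|\le\ell^{-11}$, so that $|c_t|<1.12$. Set
\[
v(P)=\frac1{\ell-1}\sum_{t\in\FF_\ell^\times}c_t\,u_{\mathbf s(t)}(tP).
\]
Clearly $|v(P_0)-1|\le\ell^{-11}$.

Let $P\ne P_0$. Some coordinate of $t(P-P_0)$ runs through all nonzero elements of $\ell^{-1}\ZZ/\ZZ$. Hence $tP$ is within $1/10$ of $tP_0$ for at most $\ell/5$ values of $t$. For these we use $|u_{\mathbf s(t)}|<1.06$. For the others, Lemma \ref{lem:peak}(1) applied to the factor with $e_0=1$ gives $|u_{\mathbf s(t)}(tP)|<0.011$. It follows that $|v(P)|<1/2$.

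The function $v^{\lceil10\log_2\ell\rceil}$ therefore has the required values. It is equivariant, and has denominator $(D_0(\ell-1)\ell^{12})^{\lceil10\log_2\ell\rceil}$. To evaluate $v$, group the terms by the $O(1)$ possible values of $\mathbf s(t)$. On each of the $\ell+1$ punctured lines of $V$, this expresses $v$ as a sum of $O(1)$ convolutions on $\FF_\ell^\times$. We compute $v(0)$ directly. The total cost is $\Ot(\ell^2B)$.
\end{proof}

\begin{thm}\label{thm:frame}
In weight $2$, a frame can be computed deterministically to any precision of $\Ot(n)$ bits in $\Ot(n^3)$ bit operations.
\end{thm}

\begin{proof}
Let $\delta_1,\delta_2$ be the functions given by Lemma \ref{lem:delta} for $P_1,P_2$. For $t\in\FF_\ell^\times$ put $\delta_{j,t}(P)=\delta_j(t^{-1}P)$, and let $\delta_{j,0}$ be the indicator function of $0$. With $*$ denoting convolution on the additive group $V$, the function $\delta_{1,t}*\delta_{2,t'}$ is within $3\ell^{-10}$ of the indicator function of $tP_1+t'P_2$.

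As $(t,t')$ runs through $\mathcal T=(\FF_\ell\times R)\cup(R\times\{0\})$, the vectors $tP_1+t'P_2$ represent each point of $\Omega$ once. For each binary digit $\beta$ in Lemma \ref{lem:criterion}, define
\[
W=\sum_{t'\in R\cup\{0\}}\Big(\sum_{t:\,(t,t')\in\mathcal T}\beta(tP_1+t'P_2)\,\delta_{1,t}\Big)*\delta_{2,t'},
\qquad w(P)=\sum_{h\in S}W(hP).
\]
Then $w$ is a function on $\Omega$, and $|w-\beta|\le3\nu\ell^{-9}\le\nu^{-3}$ since $\nu<\ell^2$.

Galois acts linearly on $V$, so dilation and convolution preserve equivariance. The product $D$ of the denominators of $\delta_1$ and $\delta_2$ is a denominator for $w$. Each of the $r+1$ inner sums takes one convolution on $\FF_\ell^\times$ for each line, and is followed by one convolution on $V$. As $r\le\log^2n$, Lemma \ref{lem:num}(1) shows that $w$ is accessible.

Finally, put $w^\tau(P)=\overline{w(\tau P)}$. The functions $D(w+w^\tau)$ and $iD(w-w^\tau)$ are integral, and equivariant under both $G_{\QQ(i)}$ and $\tau$. They are thus small elements of $\cO$, and their span contains $w$. Collecting them over the $O(\log n)$ digits gives a frame, by Lemma \ref{lem:criterion}.
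\end{proof}

\begin{cor}\label{cor:two}
For a fixed newform of weight $2$, the eigenvalue $a_p$ can be computed deterministically in $\Ot(\log^4p)$ bit operations. Consequently Theorem \ref{thm:A} holds.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:frame} and Corollary \ref{cor:frame} to each of the $O(n)$ admissible primes, and then Proposition \ref{prop:crt}. Theorem \ref{thm:A} follows from Proposition \ref{prop:reduce}, since $\sum_{p\mid m}\log^4p\le\log^4m$.
\end{proof}

\section{Higher Weight}\label{sec:higher}

Now let $k\ge2$ be arbitrary, and take $V$ semisimple.

\subsection{Existence of Frames}

The ring $\cO$ is a product of rings of integers, one for each Galois orbit in $\Omega$. It is a lattice in the Euclidean space $\cO_\RR=\cO\otimes\RR$, and $\CC^\Omega=\cO_\RR\oplus i\cO_\RR$ is an orthogonal sum of real spaces.

\begin{lem}\label{lem:minima}
The successive minima and the covering radius of $\cO$ are at most $n^{O(1)}$.
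\end{lem}

\begin{proof}
Each factor field has some degree $d\le\nu$ and is unramified outside $M\ell$. By Hensel's bound on the different, a prime $q$ divides its discriminant to a power at most $d(1+\log d/\log q)$. Its root discriminant is thus at most $\prod_{q\mid M\ell}qd=n^{O(1)}$. Taking norms, every nonzero element of the inverse different has a conjugate of absolute value at least $n^{-O(1)}$. So nonzero vectors of the dual lattice of $\cO$ have length at least $n^{-O(1)}$. By the transference inequalities \cite{Ban}, the successive minima and covering radius of $\cO$ are at most $\nu$ divided by the shortest such length.
\end{proof}

\begin{prop}\label{prop:advice}
Frames exist in every weight. Hence for every $n$ there is a table of $\Ot(n^3)$ bits with which $a_p$ can be computed deterministically in $\Ot(n^4)$ bit operations, for all primes $p$ of $n$ bits.
\end{prop}

\begin{proof}
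Let $D$ be a large fixed power of $n$. For each digit $\beta$, round the two components of $D\beta\in\cO_\RR\oplus i\cO_\RR$ to nearest points $y,y'\in\cO$. By Lemma \ref{lem:minima}, these are small and $|(y+iy')/D-\beta|\le\nu^{-3}$. Lemma \ref{lem:criterion} gives a frame, whose approximate values occupy $\Ot(n^2)$ bits. Now use Corollary \ref{cor:frame} and Proposition \ref{prop:crt}.
\end{proof}

We do not know how to find these nearest points in polynomial time. LLL reduction gives elements of size $2^{\Ot(n)}$, for which Algorithm \ref{algo:trace} is too slow. We shall make up for this with larger tables.

\subsection{Evaluation by Tables}

The following lemma adapts the data structure of Kedlaya and Umans \cite{KU}. We give the proof because our tables must be independent of $p$.

\begin{lem}\label{lem:KU}
Let $\Psi\in\ZZ[X_0,\dots,X_3]$ have degree less than $\nu$ in each variable and coefficients of $\Ot(n^2)$ bits. After a precomputation of cost $n^{O(1)}$, one can evaluate $\Psi(\xi_0,\dots,\xi_3)$ in $\Ot(n^3)$ bit operations, for any prime $p<2^n$, any monic $\Phi\in\FF_p[X]$ of degree $\nu$, and any $\xi_j\in\FF_p[X]/(\Phi)$.
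\end{lem}

\begin{proof}
Let $d=\lceil\log n\rceil$, and let $e=O(\log n/\log\log n)$ be minimal with $d^e\ge\nu$. Expanding exponents in base $d$ writes $\Psi$ as a polynomial $\Psi^*$ in the $4e$ quantities $X_j^{d^h}$, $0\le h<e$. It has the same coefficients as $\Psi$, and degree less than $d$ in each variable.

Compute the $\xi_j^{d^h}$, and lift them to $\eta_{jh}\in\ZZ[X]$ of degree less than $\nu$ with coefficients in $[0,p)$. It suffices to find $\Psi^*(\eta)\in\ZZ[X]$. This has degree less than $T=4ed\nu=\Ot(n)$ and coefficients of $\Ot(n^2)$ bits. It is therefore determined by its values at $0,\dots,T-1$ modulo $\Ot(n^2)$ primes $q$, chosen in advance with $T<q\le\Ot(n^2)$. Reducing and evaluating the $\eta_{jh}$, and afterwards interpolating and Chinese remaindering, costs $\Ot(n^3)$ in all. What remains is $\Ot(n^3)$ evaluations of $\Psi^*$ at points of the spaces $\FF_q^{4e}$.

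Let $\Psi_q^*$ be the lift of $\Psi^*\bmod q$ with coefficients in $[0,q)$. At an integer point with coordinates in $[0,q)$, its value has $O(ed\log q)=O(\log^3n)$ bits. This value is determined by its residues modulo the primes $q'$ up to $O(\log^3n)$. In the precomputation we tabulate $\Psi^*_q\bmod q'$ on the whole of $\FF_{q'}^{4e}$, for all $q$ and $q'$. This takes polynomial time, because $(q')^{4e}=n^{O(1)}$. Each evaluation then costs $(\log n)^{O(1)}$.
\end{proof}

\subsection{The Precomputation}

We use the following result, for the fixed newform $f$.

\begin{thm}[Bruin \cite{BruinThesis,Bruin}]\label{thm:bruin}
Given $\lambda$ of prime norm $\ell>k$ with $\ell\nmid M$, a Las Vegas algorithm computes in expected time $\ell^{O(1)}$ a multiplication table for the number field cut out by $V$, the automorphisms of this field, and their matrices on $V$.
\end{thm}

\begin{thm}\label{thm:higher}
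Let $\lambda$ be admissible. After a Las Vegas precomputation of expected cost $n^{O(1)}$, the residue $a_p\bmod\lambda$ can be computed deterministically in $\Ot(n^3)$ bit operations for every prime $p$ of $n$ bits.
\end{thm}

\begin{proof}
Theorem \ref{thm:bruin} gives the algebra $\cO\otimes\QQ$ as an algebra of functions on $\Omega$. All ramified primes divide $M\ell$, so we can compute its maximal order $\cO$ in polynomial time \cite{BuL}. By Lemma \ref{lem:minima}, LLL reduction gives a basis $y_0,\dots,y_{\nu-1}$ of $\cO$ with values bounded by $2^{\Ot(n)}$.

\emph{Two generators.} Put $x_c=\sum_jc^jy_j$ for $1\le c\le n^7$. Its values are again bounded by $2^{\Ot(n)}$. The discriminant of $\Phi_{x_c}$ is an integer polynomial in $c$ of degree less than $\nu^3$. This polynomial is nonzero modulo every prime $q\nmid M\ell$, because $\det(y_j(P))^2=\operatorname{disc}\cO$ is prime to $q$. Choose $c_1$ giving a nonzero discriminant, and remove from that discriminant all prime factors up to $n^7$. The remaining integer $D$ has $\Ot(n^3)$ bits. Each of its prime factors divides the discriminant for fewer than $\nu^3$ values of $c$, which excludes $\Ot(n^6)$ values in all. Testing gcds, we find $c_2$ whose discriminant is prime to $D$. For every prime $p$ of $n$ bits, one of $\Phi_{x_{c_1}}$ and $\Phi_{x_{c_2}}$ is then squarefree modulo $p$.

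\emph{Six invariants.} Identify $\FF_\ell$ with $\{0,\dots,\ell-1\}$. For $(Q_{-1},P,Q_1,Q_2)\in\Omega^4$, let $\kappa_1$ be the $c\in R$ with $Q_1=cP$, let $\kappa_2$ be the $c\in R$ with $[P,Q_2]/[P,Q_1]\in cS$, and let
\[
\kappa_3=\frac{t_P(Q_1)-t_P(Q_{-1})}{t_P(Q_1)-t_P(Q_2)}.
\]
Each is set to $0$ where it is undefined. Let $\kappa_j'$ be the indicator function of $\kappa_j\ne0$. All six functions are invariant under $GL(V)$. For any one of them, put
\[
Z(\kappa)=\sum_{P\in\Omega}\kappa(P,FP,F^2P,F^3P)=\sum_{P\in\Omega}\kappa(F^{-1}P,P,FP,F^2P).
\]
These are integers in $[0,p)$, and by Lemma \ref{lem:linear} they determine $a$. Indeed, $F$ is a scalar $\mu$ exactly when $Z(\kappa_1')=\nu$, and then $Z(\kappa_1)/\nu$ represents $\mu S$. Otherwise $a=0$ exactly when $Z(\kappa_2')=0$. In the remaining case $Z(\kappa_2)/Z(\kappa_2')$ represents $aS$, and $Z(\kappa_3)/Z(\kappa_3')$ represents $a^2/b$.

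\emph{The tables.} For both generators $x$ and all six $\kappa$, put $\Phi=\Phi_x$ and compute
\[
\Psi_\kappa=\sum_{(Q_0,\dots,Q_3)\in\Omega^4}\kappa(Q_0,\dots,Q_3)\prod_{j=0}^3\frac{\Phi(X_j)}{X_j-x(Q_j)}.
\]
By Galois invariance its coefficients are integers, and they have $\Ot(n^2)$ bits. We store $\Phi$ and the tables of Lemma \ref{lem:KU} for $\Psi_\kappa$. This ends the precomputation.

Given $p$, select a generator for which $\Phi$ is squarefree modulo $p$, and compute $\xi_j=X^{p^j}$ in $\FF_p[X]/(\Phi)$ for $0\le j\le3$. By Lagrange interpolation, the element
\[
\Psi_\kappa(\xi_0,\dots,\xi_3)\Big/\prod_{j=0}^3\Phi'(\xi_j)
\]
takes the value $\kappa(P,FP,F^2P,F^3P)$ at the root $x(P)\bmod\fP$. Its trace to $\FF_p$ is therefore $Z(\kappa)$. The numerator costs $\Ot(n^3)$ by Lemma \ref{lem:KU}. Reducing $\Phi$, computing the $\xi_j$ and the denominator, and taking the trace fit within the same bound.
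\end{proof}

\begin{cor}\label{cor:higher}
Theorem \ref{thm:B} holds.
\end{cor}

\begin{proof}
Carry out the precomputation of Theorem \ref{thm:higher} for every newform of weight $k$ and level dividing $N^2$, every bit length up to $O(n)$, and every admissible prime for that length. Then apply Propositions \ref{prop:crt} and \ref{prop:reduce}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Zeta Functions of Modular Curves}

\begin{cor}\label{cor:zeta}
Let $G\subseteq GL_2(\ZZ/N\ZZ)$ have surjective determinant. For $p\nmid N$, the zeta function of $X_G$ over $\FF_p$ can be computed deterministically in $\Ot(\log^4p)$ bit operations. In particular, so can the number of $\FF_p$-points of $X_G$ and of its Jacobian.
\end{cor}

\begin{proof}
By \cite[Appendix A]{RSZB}, the Jacobian of $X_G$ is isogenous over $\QQ$ to a product of abelian varieties attached to newforms $f_1,\dots,f_h$ of weight $2$ and level dividing $N^2$. This list, which may have repetitions, depends only on $G$. If $f_j$ has character $\varepsilon_j$ and coefficient field $K_j$, the zeta function is
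\[
\frac1{(1-T)(1-pT)}\prod_{j=1}^hN_{K_j/\QQ}\big(1-a_p(f_j)T+\varepsilon_j(p)pT^2\big).
\]
Corollary \ref{cor:two} supplies the $a_p(f_j)$.
\end{proof}

\end{document}
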